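\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{Theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\title{Quasi-conical domains with prescribed spectral measure and multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Dirichlet Laplacian on a quasi-conical open set is injective and has spectrum $[0,\infty)$. We prove that its unitary equivalence class obeys no other restriction. In every dimension $d\ge2$, each self-adjoint operator in a separable Hilbert space with these two properties is unitarily equivalent to the Dirichlet Laplacian on a connected quasi-conical open set. This set is obtained from $\R^d$ by removing disjoint balls of arbitrarily small total volume.
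\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$. The open sets $\Omega\subset\R^d$ of infinite inradius are called \emph{quasi-conical}. The Dirichlet Laplacian on such a set satisfies
\begin{equation}\label{nec}
\sigma(-\Delta_{\rm D}^\Omega)=[0,\infty),\qquad \ker(-\Delta_{\rm D}^\Omega)=\{0\}.
\end{equation}
The first identity is \cite[Thm.~X.6.5]{EE}. The second holds because no non-zero function in $H^1(\R^d)$ has vanishing gradient.

Much less is known about the nature of this spectrum for \emph{domains}, that is, connected open sets. Exterior domains have no eigenvalues \cite{Rellich}. Krej\v{c}i\v{r}\'ik and Lotoreichik \cite{KL} built a connected tower of cubes with an embedded eigenvalue and without absolutely continuous spectrum. They asked whether its singular continuous spectrum can be removed as well, the aim being a quasi-conical domain with dense pure point spectrum. The question is repeated in the recent survey \cite{K26}. Behind it lies the general problem of which spectral measures and multiplicities occur on quasi-conical domains. We solve this problem completely.

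\begin{Theorem}\label{main}
Let $d\ge2$ and let $A$ be a self-adjoint operator in a separable Hilbert space.
\begin{enumerate}
\item[(i)] $A$ is unitarily equivalent to $-\Delta_{\rm D}^\Omega$ for some connected quasi-conical open set $\Omega\subset\R^d$ if, and only if, $\sigma(A)=[0,\infty)$ and $\ker A=\{0\}$.
\item[(ii)] The set in {\rm(i)} can be chosen as the complement of a locally finite union of pairwise disjoint closed balls of arbitrarily small total volume.
\end{enumerate}
\end{Theorem}

For example, the spectrum can be purely absolutely continuous with any measurable multiplicity function $(0,\infty)\to\{1,2,\dots,\infty\}$. It can be purely singular continuous with any measure class of full support and any multiplicity function. It can be pure point with any countable dense set of positive eigenvalues and any multiplicities. The three types can also be mixed at will.

The earlier inverse results for Laplacians that we know of prescribe spectra as sets, or finitely many eigenvalues. For the Neumann Laplacian one can prescribe the essential spectrum \cite{HSS}, finitely many eigenvalues \cite{CdV}, or both \cite{HKP}; see the survey \cite{BK}. Arbitrary finite multiplicities of Dirichlet eigenvalues on bounded star-shaped domains are obtained in \cite{CLZ}. Spectral measures can be prescribed for abstract self-adjoint extensions inside a gap \cite{ABN} and, by the Gelfand--Levitan theory \cite{GL}, for one-dimensional Schr\"odinger operators. In higher dimensions the Gelfand--Levitan construction produces non-local potentials. Nor can one simply join model pieces by small windows, because the class and the multiplicity of a singular measure are unstable under arbitrarily weak coupling (cf.\ \cite{SW}).

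We construct the unitary operator as a strong limit of isometries. Each of them intertwines a part of $A$ with a Schr\"odinger operator whose potential is non-negative and has the shape of a semi-infinite waveguide. The main tool is a feedback law which keeps a whole family of generalised eigenfunctions square integrable by means of a small \emph{local} potential. The waveguide also carries unwanted absolutely continuous spectrum. Sparse barriers concentrate it on a set of small measure, where the feedback converts it into further parts of $A$. Finally, on larger and larger balls, the potential is replaced by small holes.

Several ideas are borrowed. The feedback law imitates the double commutation method \cite{GL,GT,KST}. That $L^2$ potentials can carry embedded singular measures in one dimension is due to Denisov \cite{Den} and Killip and Simon \cite{KS}, and identity \eqref{sumrule} below is a local relative of the trace formula used in \cite{DK}. The gradual replacement of an absolutely continuous background is suggested by Totik's construction \cite{Totik}. The sparse barriers follow Pearson \cite{Pearson}, and the holes come from Cioranescu and Murat \cite{CM}.

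Section~\ref{s:pre} collects facts about waveguides. The feedback law is established in Section~\ref{s:feed}. The intertwining isometries are introduced in Section~\ref{s:conf}. Their initial spaces are enlarged in Section~\ref{s:forth} and their ranges in Section~\ref{s:back}. Theorem~\ref{main} is proved in Section~\ref{s:proof}, and Section~\ref{s:disc} lists open questions.

\section{Preliminaries}\label{s:pre}

Functions are extended by zero to $\R^d$, and inner products are linear in the second argument. A \emph{test function} is a bounded measurable function with compact support.

\subsection{A model of the operator}
From now on $\sigma(A)=[0,\infty)$ and $\ker A=\{0\}$.

\begin{lem}\label{model}
$A$ is unitarily equivalent to multiplication by $\lambda$ in $\cH=\bigoplus_{i\in\mathbb N}L^2(K_i,\mu_i)$, where the sets $K_i\subset(0,\infty)$ are compact and nowhere dense, $\mu_i(K_i)>0$, and every open interval in $(0,\infty)$ contains some $K_i$. Each index is either \emph{absolutely continuous}, meaning that $\mu_i$ is Lebesgue measure, or \emph{singular}, meaning that $|K_i|=0$ and $\mu_i$ is one fixed finite singular measure $\mu_{\rm s}$.
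\end{lem}

\begin{proof}
The spectral theorem gives such a sum with Borel sets in place of the $K_i$. Run through the rational intervals in $(0,\infty)$. Each has a subinterval missing the finitely many sets selected before. Since $\sigma(A)=[0,\infty)$, we can select in it a compact nowhere dense subset, of positive measure, of one of the Borel sets. By inner regularity, what remains of each Borel set is a countable disjoint union of compact nowhere dense sets, up to measure zero.
\end{proof}

For finite $I\subset\mathbb N$ we write $\cH_I$ for the sum over $i\in I$.

\subsection{Leads and guides}
Points of $\R^d$ are written $(x,y)\in\R\times\R^{d-1}$. A \emph{lead} is a bounded function $W\ge0$ on $\R^{d-1}$ equal to a constant $\Lambda>0$ outside a ball. The operator $L=-\Delta_y+W$ has finitely many eigenvalues $E_1\le\dots\le E_m$ below $\Lambda$, the \emph{thresholds}. Let $\varphi_a$ be real orthonormal eigenfunctions, the \emph{modes}, and let $\Pi$ be the projection onto their span. The lead is \emph{admissible} if the thresholds are simple and there is a linear map $g$, from real symmetric $m\times m$ matrices to real bounded functions with compact support in $\{W=\Lambda\}$, such that
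\[
\Pi g(v)\Pi=v .
\]

\begin{lem}\label{adm}
Let $W$ be a lead and $\mathcal Z\subset\R$ a meagre set. There is an arbitrarily small bounded $w\ge0$, compactly supported in $\{W=\Lambda\}$, such that $W+w$ is admissible and has no threshold in $\mathcal Z$.
\end{lem}

\begin{proof}
A small $w\ge0$ does not change $m$. By unique continuation no product $\varphi_a\varphi_b$ vanishes on an open set, so first-order perturbation theory lets us make the thresholds simple. Put $\kappa_a=(\Lambda-E_a)^{1/2}$. From $\varphi_a=(-\Delta+\kappa_a^2)^{-1}(\Lambda-W)\varphi_a$ we get
\[
\varphi_a(r\omega)=r^{-(d-2)/2}e^{-\kappa_ar}(f_a(\omega)+o(1)),\qquad r\to\infty,
\]
with $f_a$ analytic on the sphere. If $f_a\equiv0$, expansion in spherical harmonics gives $\varphi_a=0$ near infinity, which is impossible (for $d=2$, likewise $f_a(1)\ne0$). Hence there is a direction in which no $f_a$ vanishes.

It follows that the squares $\varphi_a^2$ are linearly independent outside every ball. Further small non-negative perturbations therefore move $(E_1,\dots,E_m)$ over an open set. Choose one for which no $E_a$ lies in $\mathcal Z$ and the sums $\kappa_a+\kappa_b$, $a\le b$, are distinct. Then all products $\varphi_a\varphi_b$, $a\le b$, are linearly independent outside every ball, and functions dual to them define $g$.
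\end{proof}

A \emph{guide} with lead $W$ and \emph{level} $\ell\in(0,\Lambda]$ is an operator $H=-\Delta+V$ in $L^2(\R^d\setminus F)$ with Dirichlet conditions. Here $F$ is a finite union of disjoint closed balls, $V\ge0$ is bounded, $V\ge\ell$ outside some half-cylinder $\{x>-R,\ |y|<R\}$, and $\sup_y|V(x,y)-W(y)|\to0$ as $x\to+\infty$.

A \emph{band} is a finite union $J$ of compact intervals in $(E_1,\ell)\setminus\sigma(L)$. Its interior is denoted by $J^\circ$. With a band we fix $\beta\in(0,1/10)$ such that
$100\beta^2<\dist(J,\sigma(L)\cup[\ell,\infty))$.
The mode $a$ is \emph{open} at $\lambda\in J$ if $E_a<\lambda$, and then $k_a=(\lambda-E_a)^{1/2}$. The number of open modes is $m(\lambda)$.

\subsection{Weighted estimates}
Let $L^2_\gamma$ be the space with norm $\|u\|_\gamma=\|e^{-\gamma x}u\|$. Let $0<|\gamma|\le5\beta$ and $\lambda\in J$. The estimate $\|u\|_\gamma\le C\|(-\Delta+V-\lambda)u\|_\gamma$ holds if $V=W$, by the Fourier transform in $x$. It also holds if $V\ge\ell$ on the support of $u$, by integration by parts. Such estimates are invariant under translations and stable under uniformly small changes of $V$. They can also be \emph{glued} with a partition of unity varying on a large scale $R$, since the commutators are $O(1/R)$ in the graph norm. For every guide this gives, with a large ball $B$,
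\begin{equation}\label{fred}
\|u\|_\gamma\le C\|(H-\lambda)u\|_\gamma+C\|u\|_{L^2(B)} .
\end{equation}
Thus $H-\lambda$ is Fredholm in $L^2_\gamma$, its adjoint being $H-\lambda$ in $L^2_{-\gamma}$. For $\gamma>0$ the index is $m(\lambda)$. Indeed, after a relatively compact perturbation $V=W$ for large $x$. Passing from $-\gamma$ to $\gamma$ then admits the $2m(\lambda)$ waves $e^{\pm ik_ax}\varphi_a$, so it raises the index by $2m(\lambda)$, while by duality it reverses the sign of the index.

Elements of the kernels decay at rate $10\beta$ away from the half-cylinder, by Agmon's estimate. So the kernels are nested, and by the index formula they depend only on the sign of $\gamma$. We write $\cN(\lambda)$ for the kernel in $L^2_\beta$ and call its elements \emph{solutions}. Elements of the kernel in $L^2_{-\beta}$ are \emph{trapped}.

The guide is \emph{regular} on $J$ if there is no non-zero trapped solution for $\lambda\in J$. Equivalently,
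\begin{equation}\label{reg}
\|u\|_{-\beta}\le C_0\|(H-\lambda)u\|_{-\beta},\qquad\lambda\in J .
\end{equation}
Then $H-\lambda$ has a real right inverse $\cR(\lambda)$ in $L^2_\beta$, continuous in $\lambda$ and of norm at most $C_0$. The spaces $\cN(\lambda)$ form a continuous bundle of rank $m(\lambda)$. If $\|U\|_\infty\le1/(2C_0)$, then $H+U$ satisfies \eqref{reg} with $2C_0$, and $\iota_U=(1+\cR U)^{-1}$ maps $\cN(\lambda)$ isomorphically onto the solution space of $H+U$. If $U$ is supported in $\{x\ge X\}$, then
\begin{equation}\label{local}
\|e^{-\beta(x-X)}(\iota_Uu-u)\|\le2C_0\|U\|_\infty[u]_X,\qquad [u]_X:=\|1_{x>X-1}e^{-\beta(x-X)}u\| .
\end{equation}

We regard solutions as functions of $x$ with values in $L^2(\R^{d-1})$. If $\{x>X-1\}$ misses $F$ and $|V-W|\le1$ there, elliptic regularity gives
\[
|u|_X:=\|u'(X)\|+\|(L+1)^{1/2}u(X)\|\le C[u]_X .
\]

\subsection{Scattering states}
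The \emph{amplitude} $\alpha(u,x)=(\alpha^+,\alpha^-)\in\mathbb C^{2m(\lambda)}$ of $u$ at $x$ is defined by requiring that the \emph{free wave}
\[
\sum_{a\text{ open}}(4\pi k_a)^{-1/2}\big(\alpha_a^+e^{ik_ax}+\alpha_a^-e^{-ik_ax}\big)\varphi_a
\]
have the same Cauchy data at $x$ as $u$ in the open modes.

More generally, let $\cL$ be self-adjoint and bounded below, with no spectrum in $(-100\beta^2,100\beta^2)$. Let $-b''+\cL b=\Xi$ on $(X,\infty)$, with $b,\Xi=O(e^{5\beta x})$. Denote the components in the positive and negative subspaces of $\cL$ by $b_\pm$, and put $\kappa=\cL_+^{1/2}\ge10\beta$. Define the amplitude of $b_-$ as above. Variation of constants gives
\begin{equation}\label{ode}
\begin{gathered}
b_+(t)=e^{-(t-X)\kappa}b_+(X)+\int_X^\infty\frac{e^{-|t-s|\kappa}-e^{-(t+s-2X)\kappa}}{2\kappa}\,\Xi_+(s)\,ds,\\
\|\partial_t\alpha(b,t)\|\le C\|\Xi_-(t)\| .
\end{gathered}
\end{equation}

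A guide is \emph{tame} outside a compact null set $N$ if the following holds on every band disjoint from $N$. The limit $\alpha(u)=\lim_{x\to\infty}\alpha(u,x)$ exists, uniformly in $\lambda$ and in $u\in\cN(\lambda)$ with $\|u\|_\beta\le1$, and it vanishes only for trapped $u$. By \eqref{ode} with $\cL=L-\lambda$, the solution $u$ then approaches the free wave with amplitude $\alpha(u)$.

\begin{lem}\label{pars}
Let $H$ be regular on $J$ and tame outside $N$. For $\lambda\in J\setminus N$ the maps $\alpha^\pm:\cN(\lambda)\to\mathbb C^{m(\lambda)}$ are isomorphisms, and $\alpha^-=S\alpha^+$ with $S(\lambda)$ unitary. Let $e_a(\lambda)$ be the solution whose $\alpha^+$ is the $a$th basis vector $\mathbf 1_a$. Then $\cF f=(\langle e_a(\lambda),f\rangle)_a$ defines a unitary map of the range of $1_{J^\circ\setminus N}(H)$ onto $\bigoplus_aL^2(J\cap(E_a,\infty))$ which diagonalises $H$. For test functions $f$ and solutions $u$,
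\begin{equation}\label{pair}
\langle u,f\rangle=\langle\alpha^+(u),\cF f(\lambda)\rangle,\qquad\text{and}\qquad S\cF f=\overline{\cF f}\ \text{ if $f$ is real}.
\end{equation}
\end{lem}

\begin{proof}
Green's formula gives $|\alpha^+|=|\alpha^-|$, whence the first claim and the first formula in \eqref{pair}. The second formula follows from $\alpha^\pm(\bar u)=\overline{\alpha^\mp(u)}$.

Suppose first that $V=W$ for large $x$. For complex $z$ near $J$ there is a unique $u_z\in L^2_\beta$ with $(H-z)u_z=f$ and $\alpha^-(u_z)=0$. It is continuous in $z$ and equals $(H-z)^{-1}f$ if $\operatorname{Im}z>0$. Green's formula gives $\alpha^+(u_\lambda)=2\pi i\,\cF f(\lambda)$ and $\operatorname{Im}\langle f,u_\lambda\rangle=\pi|\cF f(\lambda)|^2$. By Stone's formula, the spectral measure of $f$ on $J^\circ$ is $|\cF f|^2d\lambda$.

In general, replace $V$ by $W$ on $\{x>X\}$ and let $X\to\infty$. These operators converge to $H$ in the norm-resolvent sense. By \eqref{local} and tameness, their solutions $e_a$ converge to those of $H$, locally uniformly on $J\setminus N$. So the formula for the spectral measure persists on $J^\circ\setminus N$. The range of $\cF$ is invariant under multiplication by bounded functions, and its fibres are full because the $e_a(\lambda)$ are linearly independent.
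\end{proof}

\subsection{Families of solutions}
Let $A_0$ be multiplication by $\lambda$ in a finite sum $\cH_0$ of spaces $L^2(\nu)$, with finite measures $\nu$ supported in $J$. A \emph{family} is an operator $\Psi:\cH_0\to L^2_\beta$ given on each summand by
\[
\Psi h=\int\psi(\lambda)h(\lambda)\,d\nu,\qquad\psi(\lambda)\in\cN(\lambda)\ \text{real},\qquad\int\|\psi\|_\beta^2\,d\nu<\infty .
\]
The quantities $[\Psi]_X$, $|\Psi|_X$ and $\|\Psi(x)\|$ are Hilbert--Schmidt norms, whereas $\|1_{x<X}\Psi\|$ is the operator norm into $L^2$. A family which is bounded into $L^2$ intertwines $A_0$ and $H$.

Real linear maps of solutions, such as $\iota_U$, act on families pointwise in $\lambda$. If all $\nu$ are restrictions of $\mu_{\rm s}$, then $\Psi$ is injective exactly when the solutions $\psi(\lambda)$ of the different summands are linearly independent $\mu_{\rm s}$-a.e., because $\ker\Psi$ is $A_0$-invariant. Hence pointwise injective maps preserve injectivity.

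\begin{lem}\label{dos}
Let $T:\cH_0\to L^2$ be a contraction intertwining $A_0$ and a guide $H$. Then
\[
\limsup_{X\to\infty}\,[T]_X^2\le C\,|\sigma(A_0)|,
\]
where $C$ depends only on $W$, $J$ and $\beta$. If $T$ is real, it is a family.
\end{lem}

\begin{proof}
Let $\phi$ be continuous, equal to $1$ on $\sigma(A_0)$ and supported near it, with $0\le\phi\le1$. Then $TT^*\le\phi(H)^2$. By heat kernel domination and elliptic regularity, the kernel of $\phi(H)^2$ is bounded, and uniformly continuous away from $F$. The square root $\varrho$ of its diagonal satisfies Kato's inequality $\Delta\varrho\ge(V-\max\operatorname{supp}\phi)\varrho$, so it decays at rate $9\beta$ away from the half-cylinder. Thus $T$ is Hilbert--Schmidt into $L^2_\beta$, and its integral kernel consists of solutions.

The translates of $H$ converge to $-\Delta+W$ in the strong resolvent sense. With the bounds above, this gives
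\[
\int_{X<x<X+1}\varrho^2\longrightarrow\frac1{2\pi}\sum_a\int_\R\phi(E_a+\xi^2)^2\,d\xi\le C\int\phi^2 .
\]
Sum over unit slabs with the exponential weight and let $\phi\downarrow1_{\sigma(A_0)}$.
\end{proof}

\section{Embedding a family in the spectrum}\label{s:feed}

In this section we show that a family which is almost contractive up to a point $X$, and small there, can be made contractive on the whole space.

\begin{prop}\label{feed}
Fix an admissible lead $W$, a band $J$, and $\beta$, $C_0$. There are $\delta_0,C>0$ with the following property. Let $H$ be a guide with lead $W$ satisfying \eqref{reg}, and let $0<\delta<\delta_0$. Suppose that $\{x>X-1\}$ misses $F$, that $|V-W|\le\delta$ there, and that a family $\Psi_0$ satisfies
\[
\|1_{x<X}\Psi_0\|\le1+\delta,\qquad[\Psi_0]_X\le\delta .
\]
Then there is $U$, supported in $\{x\ge X\}$, with $\|U\|_\infty\le C\delta$, such that $H+U$ is a guide with the same lead and level, and $\iota=\iota_U$ has the following properties.
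\begin{enumerate}
\item[(i)] $\Psi=(1-\sqrt\delta)\,\iota\Psi_0$ is a contraction into $L^2$.
\item[(ii)] If $\lambda\in J$, $u\in\cN(\lambda)$ and $\dist(\lambda,\sigma(A_0))\ge\sqrt\delta$, then for all $x\ge X$
\[
|\alpha(\iota u,x)-\alpha(u,X)|\le C\sqrt\delta\,[u]_X,\qquad\|\iota u(x)\|\le C[u]_X .
\]
\item[(iii)] If $|\sigma(A_0)|=0$, then $H+U$ is tame outside $\sigma(A_0)$. Moreover, there is an operator $\Theta$ on $L^2$, independent of $\lambda$ and of Hilbert--Schmidt norm at most $C\sqrt\delta$, such that
\[
|\alpha(\iota u)-\alpha(u,X)|\le C\sqrt\delta\,[u]_X+\|\Theta1_{x<X}u\|,\qquad u\in\cN(\lambda),\ \lambda\in J\setminus\sigma(A_0).
\]
\end{enumerate}
\end{prop}

The proof has four steps. Constants in $\lesssim$ depend only on $W,J,\beta,C_0$.

\subsubsection*{Step 1: the feedback equation}
Let $v$ be a measurable function on $(X,\infty)$ whose values are real symmetric matrices of Hilbert--Schmidt norm $|v|\le8\delta$. Put $U=1_{x>X}(W+g(v)-V)$ and define $\Psi$ as in (i). Then
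\[
-\Psi''+(L+g(v))\Psi=\Psi A_0\qquad(x>X).
\]
Let $P(x)=1-\int_{-\infty}^x\Psi(t)^*\Psi(t)\,dt$. By \eqref{local}, $P(X)\ge\sqrt\delta$ and $|\Psi|_X\lesssim\delta$. Green's formula gives
\begin{equation}\label{green}
PA_0-A_0P=\Psi^*\Psi'-\Psi'^*\Psi .
\end{equation}
As long as $P(x)$ is positive and invertible, put
\[
Q=\Psi P^{-1}\Psi^*,\qquad q=\|\Psi P^{-1/2}\|^2+\|\Psi'P^{-1/2}\|^2,
\]
and put $q=\infty$ afterwards. Since $P'\ge-qP$, the operator $P$ cannot degenerate while $q$ stays bounded. The trace norm of $Q'$ is at most $q+q^2$. Take a continuous $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\delta]$ and to $0$ on $[2\delta,\infty]$. We solve
\begin{equation}\label{fix}
v(x)=-2\chi\Big(\sup_{X\le t\le x}q(t)\Big)\,\Pi Q'(x)\Pi .
\end{equation}

The right-hand side maps the weak-$*$ compact convex set $\{|v|\le8\delta\}$ into itself. Let $v_n\to v$ weak-$*$. For each solution $u$, the functions $\iota_{U_n}u=u-\cR U_n\iota_{U_n}u$ are bounded in $L^2_\beta$, locally bounded in $H^2$, and decay uniformly away from the half-cylinder. Hence they converge to $\iota_Uu$ in $L^2(\{x<x_0\})$ and in $C^1([X,x_0];L^2)$ for every $x_0$. By dominated convergence, $\Psi_n$, $\Psi_n'$ and $P_n$ converge locally uniformly. So the right-hand side of \eqref{fix} converges pointwise and boundedly. The Schauder--Tychonoff theorem gives a solution $v$, which we now fix.

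\subsubsection*{Step 2: an identity}
Put $Q_1=\Psi'P^{-1}\Psi^*$, $Q_2=\Psi'P^{-1}\Psi'^*$, $Q_3=\Psi A_0P^{-1}\Psi^*$ and $L_v=L+g(v)$. From $(P^{-1})'=P^{-1}\Psi^*\Psi P^{-1}$ we get
\begin{align*}
Q'&=Q_1+Q_1^*+Q^2,\qquad Q_1'=L_vQ+Q_2-Q_3+Q_1Q,\\
(Q_2+Q_3)'&=L_vQ_1^*+Q_1L_v+Q_1Q_1^*+Q_3Q+\Psi'[A_0,P^{-1}]\Psi^* .
\end{align*}
By \eqref{green} the last term equals $Q_1^2-Q_2Q$. Therefore
\[
\tr(Q_2+Q_3+Q_1Q)'=\tr(L_vQ')+2\tr(Q_1Q').
\]
All operators are real, so $2\tr(Q_1Q')=\tr(Q'^2-Q^2Q')$. We obtain
\begin{equation}\label{sumrule}
\cQ'=\tr(g(v)Q')+\tr(Q'^2),\qquad\cQ:=\tr\big(Q_2+Q_3-LQ+Q_1Q+\tfrac13Q^3\big).
\end{equation}

\subsubsection*{Step 3: the cut-off is never active}
We have $q(X)\lesssim\delta^{3/2}$. Suppose that $q\le\delta$ on $[X,x_1]$, and fix $x$ in this interval. Freeze the weight at $x$ by setting
\[
b(t)=\Psi(t)P(x)^{-1/2},\qquad\tilde A=P(x)^{1/2}A_0P(x)^{-1/2}.
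\]
By \eqref{green}, $\|\tilde A-\tilde A^*\|_{\rm HS}\le q(x)$. Since $1-P(x)$ is compact, $P(x)$ has an eigenbasis, with eigenvalues $p_j$. In this basis the entries of $\tilde A-A_0$ and $\tilde A-\tilde A^*$ are those of $A_0$ multiplied by $s-1$ and $s-s^{-1}$ respectively, where $s=(p_j/p_l)^{1/2}$. As $|s-1|\le|s-s^{-1}|$,
\begin{equation}\label{tilde}
\|\tilde A-A_0\|\le q(x).
\end{equation}

The operator $\cL b=Lb-bA_0$ on Hilbert--Schmidt operators satisfies the assumptions of \eqref{ode}, and
\[
-b''+\cL b=\Xi:=-g(v)b+b(\tilde A-A_0),\qquad\|\Xi\|\lesssim\delta\|b\| .
\]
We claim that
\begin{equation}\label{growth}
\|b(t)\|\lesssim\delta^{1/2}e^{\beta|t-x|}\quad(t\ge X),\qquad|b|_X\lesssim\delta^{3/4}e^{\beta(x-X)} .
\end{equation}
For $t\le x$, and for the second bound, use $P(x)\ge e^{-\delta(x-t)}P(t)$. For $t\ge x$, apply \eqref{ode} on $(x,\infty)$. It shows that the finite number $s=\sup_{t\ge x}e^{-\beta(t-x)}\|b(t)\|$ satisfies $s\lesssim\delta^{1/2}+\delta s$. This proves \eqref{growth}.

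Now \eqref{ode} on $(X,\infty)$ gives $\|\kappa b_+(x)\|\lesssim\delta^{3/4}$. By \eqref{tilde},
\[
\cQ(x)=\|b'(x)\|^2-\langle b(x),\cL b(x)\rangle+O(\delta^2).
\]
Since $-\cL\ge100\beta^2$ on its negative subspace, it follows that
\begin{equation}\label{coer}
\cQ(x)\ge c\,q(x)-C\delta^{3/2},\qquad\cQ(X)\le C\delta^{3/2}.
\end{equation}

Next, $z=(1-\Pi)b$ lies in the positive subspace of $\cL$. It solves the same equation with source $-(1-\Pi)g(v)b+z(\tilde A-A_0)$. Apply \eqref{ode}, absorb the second term at the cost of lowering the rate from $10\beta$ to $9\beta$, and insert \eqref{growth}. This bounds $\|z(x)\|+\|z'(x)\|$. Every term of $Q'-\Pi Q'\Pi$ contains a factor $z(x)$ or $z'(x)$, so its trace norm $r(x)$ satisfies
\begin{equation}\label{off}
r(x)\lesssim\delta^{1/2}\big(\|z(x)\|+\|z'(x)\|\big)\lesssim\delta^{5/4}e^{-8\beta(x-X)}+\delta\int_X^\infty e^{-8\beta|x-t|}|v(t)|\,dt .
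\end{equation}
Young's inequality, with $|v|\le8\delta$ beyond $x_1$, yields
$\int_X^{x_1}r^2\lesssim\delta^{5/2}+\delta^2\int_X^{x_1}|v|^2$.

On $[X,x_1]$ we have $\Pi Q'\Pi=-v/2$. So \eqref{sumrule} gives
\[
\cQ'\le-\tfrac14|v|^2+C|v|r+r^2\le-\tfrac18|v|^2+Cr^2 .
\]
Integrating and using \eqref{coer}, we arrive at
\[
q(x_1)+\int_X^{x_1}|v|^2\lesssim\delta^{3/2}.
\]
For small $\delta$, therefore, $q$ never reaches $\delta$. Then $P(x)>0$ for all $x$, which is (i). Moreover, $v=-2\Pi Q'\Pi$ is square integrable, and it is Lipschitz by the formulae for $Q'$ and $Q_1'$. Hence $v\to0$ and $H+U$ is a guide.

\subsubsection*{Step 4: the other solutions}
Put $Y=g(v)+2Q'$ and $\Phi=\Psi P^{-1}$. By Step 3,
\[
\Pi Y\Pi=0,\qquad\|Y\|_{L^\infty}+\|Y\|_{L^2}\lesssim\delta^{3/4},\qquad\|Y(x)\|\to0 .
\]
For a solution $u$ of $H+U$ put $\eta(x)=\int_{-\infty}^x\Psi^*u$ and $w=u+\Phi\eta$. Green's formula gives $(A_0-\lambda)\eta=\Psi^*u'-\Psi'^*u$. Differentiating twice and using this identity and \eqref{green}, we get the commutation formulae
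\begin{equation}\label{comm}
-\Phi''+(L+Y)\Phi=\Phi A_0,\qquad-w''+(L+Y)w=\lambda w .
\end{equation}
Both $\Phi$ and $w$ are $O(e^{2\beta x})$.

Write the equation for $w$ as the integral system \eqref{ode} with $\Xi=-Yw$ and data $w_+(X)$, $\alpha(w,X)$. Because $\Pi Y\Pi=0$, we have $\|\Xi_-\|\le\|Y\|\,\|w_+\|$. The system is therefore a contraction in the norm $\sup\|w\|+\|w_+\|_{L^2}$. It is also a contraction in the norm $\sup e^{-3\beta x}\|w\|$, so $w$ coincides with the bounded solution. Thus
\begin{equation}\label{bdd}
\sup_{x\ge X}(\|w\|+\|w'\|)\lesssim|w|_X,\qquad\int_x^\infty|\partial_t\alpha(w,t)|\,dt\lesssim\|Y\|_{L^2(x,\infty)}|w|_X .
\end{equation}
In the same way $\Phi$ and $\Phi'$ are bounded.

Let $D=\dist(\lambda,\sigma(A_0))\ge2q(x)$. By \eqref{tilde}, the operator $P^{-1/2}(A_0-\lambda)^{-1}P^{1/2}=(\tilde A^*-\lambda)^{-1}$ has norm at most $2/D$. With $w'=u'+\Phi'\eta+Qu$ and $\Phi'=\Psi'P^{-1}+Q\Phi$, this gives
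\begin{equation}\label{close}
\|w-u\|+\|w'-u'\|\lesssim\frac{q(x)}{D}\,(\|u\|+\|u'\|)
\end{equation}
at the point $x$. Similarly, $|w-u|_X\lesssim\delta D^{-1}|u|_X$. Statement (ii) follows from \eqref{local}, \eqref{bdd} and \eqref{close}.

Let now $|\sigma(A_0)|=0$. By (i) and Lemma~\ref{dos}, $\Psi(x)\to0$ and $\Psi'(x)\to0$. Hence
\[
q=\langle\Psi,\Phi\rangle_{\rm HS}+\langle\Psi',\Phi'-Q\Phi\rangle_{\rm HS}\longrightarrow0 .
\]
On any band disjoint from $\sigma(A_0)$ we may use \eqref{bdd} and \eqref{close}, starting from a sufficiently distant point. They show that $\alpha(u,x)$ converges uniformly, to $\lim\alpha(w,x)$. If this limit vanishes, $w$ solves the system with the amplitude integrated from $+\infty$. That system is a contraction in the norm $\sup e^{2\beta x}\|w\|$ as well, so $u$ is trapped. This proves tameness.

Finally, $|\Phi|_X\lesssim\sqrt\delta$ and $\eta(X)=\Psi^*1_{x<X}u$. The estimate in (iii) follows from \eqref{local} and \eqref{bdd}, with $\Theta$ a constant multiple of $\big((L+1)^{1/2}\Phi(X),\Phi'(X)\big)\Psi^*$. \qed

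\section{Partial realisations}\label{s:conf}

\begin{dfn}
A \emph{configuration} $\fc=(H,J,I,T)$ consists of:
\begin{enumerate}
\item[(a)] a guide $H$ with admissible lead, regular on the band $J$ and tame outside a compact null set $N$;
\item[(b)] a finite set $I$ of indices such that $K:=\bigcup_{i\in I}K_i\subset J^\circ$;
\item[(c)] an isometry $T:\cH_I\to L^2$ intertwining $A$ and $H$, whose restriction $T_{\rm s}$ to the singular summands is real, and which on each absolutely continuous summand has the form
\[
Th=\int_{K_i}\omega_i(\lambda)h(\lambda)e_{a(i)}(\lambda)\,d\lambda,\qquad|\omega_i|=1 .
\]
Here the mode $a(i)$ is open on $K_i$, and $a(i)\ne a(j)$ if $i\ne j$ and $K_i\cap K_j\ne\varnothing$.
\end{enumerate}
\end{dfn}

We always include the singular $K_i$, $i\in I$, in $N$. By Lemma~\ref{pars}, any such choice of modes and phases, together with any real intertwining isometry $T_{\rm s}$, defines an isometry $T$.

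Fix a ball, called \emph{frozen}. We write $\fc_n\to\fc$ if $I_n\supset I$, $T_n\to T$ strongly on $\cH_I$, the holes are the same, $V_n\to V$ locally uniformly, and $V_n=V$ on the frozen ball. Diagonal arguments apply to this convergence. It implies strong resolvent convergence. So $\|T^*f\|$ is lower semicontinuous, and so is $\|1_O(H)f\|$ for open $O\subset\R$.

\begin{lem}\label{crit}
Let $\fc_n\to\fc$ with $I_n=I$; the sequence may be constant. Let $H_n'$ be tame guides with admissible leads, regular on bands whose interiors contain $K$. Assume the following for all test functions $f$.
\begin{enumerate}
\item[(a)] $H_n'$ has an injective contractive family $\Psi_n$ on the singular summands of $\cH_I$, possibly together with further singular summands, and $\langle\Psi_nh-T_nh,f\rangle\to0$ for singular $h\in\cH_I$.
\item[(b)] For each absolutely continuous $i\in I$ there are solutions $u_n(\lambda)$ of $H_n'$ and unimodular functions $\zeta_n$ such that, in measure on $K_i$ and after a relabelling of the modes,
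\[
\langle u_n-e_{a(i),n},f\rangle\to0,\qquad\alpha^+(u_n)-\zeta_n\mathbf 1_{a(i)}\to0 .
\]
\end{enumerate}
Then the $H_n'$ carry configurations with $T_n'\to T$ strongly on $\cH_I$.
\end{lem}

\begin{proof}
Let $T'_{n,\rm s}$ be the isometric factor in the polar decomposition of $\Psi_n$. It is real and intertwining. The contractions $\Psi_n$ converge weakly to an isometry on the old summands, hence strongly. Since $\|h-|\Psi_n|h\|^2\le\|h\|^2-\|\Psi_nh\|^2$, we also get $T'_{n,\rm s}h\to Th$.

By \eqref{pair}, $\bar\zeta_n(\cF_n'f)_{a(i)}-(\cF_nf)_{a(i)}\to0$ in measure. This sequence is bounded in $L^2(K_i)$, so it tends to zero weakly. With the phases $\zeta_n\omega_{i,n}$, the isometries $T_n'$ thus converge to $T$ weakly, hence strongly.
\end{proof}

We use two kinds of modification: small perturbations, and changes made far away.

\begin{lem}\label{pert}
Let $\fc$ be a configuration. Let $H_n$ be guides which coincide with $H$ on a fixed half-space $\{x>x_0\}$ and satisfy \eqref{reg} uniformly. Let $j_n(\lambda):\cN(\lambda)\to\cN_n(\lambda)$ be real linear maps, continuous in $\lambda$, and let $X_n\to\infty$ with
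\[
e^{\beta X_n}\sup_{\lambda\in J}\|j_n(\lambda)-1\|_{\cN(\lambda)\to L^2_\beta}\to0 .
\]
Then there are $U_n$, supported in $\{x\ge X_n\}$, with $\|U_n\|_\infty\to0$, such that the $H_n+U_n$ carry configurations with $T_n\to T$ strongly.
\end{lem}

\begin{proof}
By Lemma~\ref{dos}, Proposition~\ref{feed} applies to $j_nT_{\rm s}$ at $X_n$ with $\delta_n\to0$. Parts (i) and (ii) give (a) and (b) of Lemma~\ref{crit}, with $u_n=\iota j_ne_{a(i)}$. Part (iii) gives tameness.
\end{proof}

Let $Z\ge0$ be a bounded potential, equal to the lead $W$ of $\fc$ for $x<0$ and to an admissible lead $W'$ for $x>x_0$, with $Z\ge\ell$ for large $|y|$. Suppose that $J$ is a band for both leads and that $-\Delta+Z$ satisfies \eqref{reg}. Suppose also that, for each free wave $u_\infty$ of $W$ with amplitude $\alpha$, we are given $z\in L^2_\beta$, linear in $\alpha$ and continuous in $\lambda$, such that $(-\Delta+Z-\lambda)(u_\infty+z)=0$. Let $M(\lambda)\alpha$ be the amplitude of $u_\infty+z$ for $x>x_0$. Put $D=\diag(e^{ik_aX})$ and $\mathbf D=D\oplus D^{-1}$, and define $\mathbf D'$ likewise for $W'$.

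\begin{lem}\label{splice}
For large $X$ there are tame guides $H_X$ with lead $W'$, regular on $J$ and equal to $H$ on $\{x<X\}$, with $\|V_X-V\|_\infty\le\|Z-W\|_\infty+o(1)$. They satisfy Lemma~\ref{crit}\,{\rm(a)} as $X\to\infty$. For $\lambda\in J\setminus N$ and $u\in\cN(\lambda)$ they have solutions $u_X$ such that $u_X\to u$ locally and
\[
\alpha(u_X)=\mathbf D'^{-1}M\mathbf D\,\alpha(u)+o(1).
\]
\end{lem}

\begin{proof}
Let $\tilde H$ have the potential $\tilde V$ equal to $V$ for $x<X$ and to $Z(x-X,y)$ for $x>X$. Gluing over $X/3<x<2X/3$ gives \eqref{reg} for $\tilde H$, uniformly in $X$. Let $\tilde\cR$ be the right inverse. The map $j=1-\tilde\cR(\tilde V-V)$ sends solutions of $H$ to solutions of $\tilde H$ and tends to the identity on them, uniformly in $\lambda$. Moreover,
\[
\|e^{-\beta(x-X)}(jT_{\rm s}-T_{\rm s})\|_{\rm HS}\le C[T_{\rm s}]_X\to0 .
\]

Given $u$, let $z$ correspond to the amplitude $\mathbf D\alpha(u)$. Put $\tilde u=u+\chi(x/X)z(x-X,y)$, where $\chi$ rises smoothly from $0$ to $1$ on $[1/3,2/3]$. Since $u$ approaches a free wave, $\|e^{-\beta(x-X)}(\tilde H-\lambda)\tilde u\|\to0$. Subtracting $\tilde\cR(\tilde H-\lambda)\tilde u$ gives a solution with the stated amplitude at $X+x_0+1$. Now apply Proposition~\ref{feed} to $jT_{\rm s}$ at this point, with $\delta\to0$.
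\end{proof}

\section{Enlarging the initial space}\label{s:forth}

\begin{prop}\label{forth}
Let a configuration $\fc$, an index $i$, a test function $f$ and $\eps,\rho_0>0$ be given. There are configurations $\fc_n\to\fc$ such that $i\in I_n$,
\[
\|1_{J_n^\circ}(H_n)f\|^2>\|f\|^2_{L^2(\R^d\setminus F)}-\eps,
\]
and $V_n=0$ on a ball of radius $\rho_0$ disjoint from $F$ and from the frozen ball.
\end{prop}

Each of the following steps approximates the result of the preceding one, so a diagonal choice proves the proposition.

\subsubsection*{Step 1: a new lead}
Since $\ker H=\{0\}$, we can choose $\eta>0$ and $\Lambda'>\Lambda$ such that $(\eta,\Lambda')$ contains $K\cup K_i$ and all but less than $\eps$ of the spectral measure of $f$. The thresholds of the lead $W_\rho=\Lambda1_{|y|>\rho}$ are continuous and strictly decreasing in $\rho$, and they tend to zero. As $K$ is nowhere dense, there is $\rho>\rho_0$ for which they avoid $K\cup\sigma(L)$ and more than $|I|$ of them lie below $\eta$. Shrink $J$ around $K$ so that it avoids them too. For $|y_R|=R$ large, let $W'$ be an admissible perturbation, of size at most $1/R$, of
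\[
W-\Lambda1_{|y-y_R|<\rho}+(\Lambda'-\Lambda)1_{|y|>3R}.
\]
By Lemma~\ref{adm} we may assume that its thresholds avoid $K\cup K_i$ and the atoms of the spectral measure of $f$. As $R\to\infty$, the thresholds of $W'$ below any fixed energy less than $\Lambda$ approach those of $W$ and $W_\rho$. In particular, $W'$ has modes $\varphi_a'\to\varphi_a$, with wave numbers $k_a'\to k_a$.

Let $\chi(x)$ be smooth, equal to $0$ for $x<0$ and to $1$ for $x>1$, with $\chi'>0$ in between. Put $Z=(1-\chi)W+\chi W'$. The guide with potential $V_\rho=\Lambda-\Lambda\chi(x)1_{|y|<\rho}$ has no trapped solution $u\ne0$. Indeed, multiplication by $\partial_x\bar u$ gives $\int\partial_xV_\rho\,|u|^2=0$, so $u$ vanishes on an open set. Gluing in $y$ the estimates for $W$, for the translate of $V_\rho$, and for the region $\{Z\ge\Lambda\}$, we see that $-\Delta+Z$ satisfies \eqref{reg} uniformly in large $R$.

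The functions $(1-\chi)e^{\pm ik_ax}\varphi_a+\chi e^{\pm ik_a'x}\varphi_a'$ solve the equation for $Z$ up to an error which is supported in $\{0\le x\le1\}$ and tends to zero in $L^2$. Correct them with the right inverse. Then $M$ tends to the inclusion of the old modes among the new ones as $R\to\infty$. Lemmata~\ref{splice} and~\ref{crit}, with $X=X(R)$ large, give configurations converging to $\fc$. Their potentials vanish on a half-cylinder of radius $\rho$. We choose a ball of radius $\rho_0$ in it and enlarge the frozen ball to contain it.

For each $R$, choose a finite union $J'\subset(\eta,\Lambda')$ of compact intervals avoiding the thresholds of $W'$. We require that its interior contain $K\cup K_i$ and all but less than $\eps$ of the spectral measure of $f$. By lower semicontinuity the last property persists if $X(R)$ is large, and also in the following steps.

\subsubsection*{Step 2: a higher level}
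Denote the new configuration again by $\fc$. Choose $x_0$ such that $V=\Lambda'$ whenever $x>x_0$ and $|y|$ is large. Let $V_n=\max(V,\Lambda')$ on $\{x<x_0,\ |(x,y)|>n\}$ and $V_n=V$ elsewhere. These guides have level $\Lambda'$ and, by gluing, satisfy \eqref{reg} on $J$ uniformly. The maps $j_n=1-\cR_n(V_n-V)$ tend to the identity on solutions, so Lemma~\ref{pert} applies. Now $J'$ is a band.

\subsubsection*{Step 3: removing trapped solutions}
We use Fermi's golden rule, as in \cite{AHS}. Choose $\beta$ suitable for both $J$ and $J'$. By \eqref{fred} and orthogonality, only finitely many $\lambda\in J'$ have a non-zero space $\mathcal T$ of trapped solutions. For each of them $\dim\cN(\lambda)=\dim\mathcal T+m(\lambda)>\dim\mathcal T$.

Fix a ball $O$, outside $F$ and the frozen ball, on which $V\ge\ell$. We claim that there is a real $w\in C_0^\infty(O)$ for which
\begin{equation}\label{bad}
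\langle e,wu\rangle=t\langle e,u\rangle\quad\text{for all }e\in\cN(\lambda)
\end{equation}
has no solution with $\lambda\in J'$, $t\in\R$ and real $u\in\mathcal T\setminus\{0\}$. The condition involves only finitely many linear functionals of $w$. For fixed $(t,u)$ it defines an affine subspace of codimension $\dim\cN(\lambda)$, by unique continuation. The pairs $(t,\R u)$ form a manifold of the smaller dimension $\dim\mathcal T$. This proves the claim.

Apply Lemma~\ref{pert}, on the band $J$, to $H+s_nw$ with $s_n=e^{-2\beta n}$, $X_n=n$ and $j_n=\iota_{s_nw}$. Suppose that infinitely many of the operators $H+s_nw+U_n$ have a real trapped solution $u_n$ at some $\lambda_n\in J'$, normalised by $\|u_n\|_{-4\beta}=1$. By \eqref{fred}, along a subsequence $\lambda_n\to\lambda$ and $u_n$ converges weakly to a trapped solution $u\ne0$ of $H$. For $e\in\cN(\lambda)$,
\[
(\lambda_n-\lambda)\langle e,u_n\rangle=s_n\langle e,wu_n\rangle+O(e^{-3\beta n}).
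\]
The choice $e=u$ shows that $(\lambda_n-\lambda)/s_n$ converges. Dividing by $s_n$ then gives \eqref{bad}, a contradiction. So the new guides are regular on $J'$, which we take as the band.

\subsubsection*{Step 4: the new summand}
Let $i\notin I$. More than $|I|$ modes are open on $J'$. If $i$ is absolutely continuous, we assign an unused mode to it. If $i$ is singular, choose a bounded measurable real section $\psi(\lambda)\in\cN(\lambda)$ over $K_i$, linearly independent of the sections of $T_{\rm s}$. Adjoin $e^{-2\beta X}\psi$ to $T_{\rm s}$. Apply Proposition~\ref{feed} at $X\to\infty$, and then Lemma~\ref{crit}. \qed

\section{Enlarging the range}\label{s:back}

In this section the lead and the band are fixed, and $f$ is a real test function.

\begin{prop}\label{back}
For every configuration $\fc$ there are $\fc_n\to\fc$ with $\liminf\|T_n^*f\|\ge\|1_{J^\circ}(H)f\|$.
\end{prop}

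Let $J_a=J\cap(E_a,\infty)$. Let $\Sigma_a\subset J_a$ be the union of the sets $K_i$ over the absolutely continuous $i\in I$ with $a(i)=a$.

\subsubsection*{Step 1: sparse barriers}
We first find $\fc_n\to\fc$, with the same indices and modes, such that $\|V_n-V\|_\infty\to0$ and
\begin{equation}\label{conc}
(\cF_nf)_a\to0\quad\text{in measure on }J_a\setminus\Sigma_a,\text{ for every }a .
\end{equation}
Given $\theta>0$, choose real $v_a\in C_0^\infty(0,\infty)$ such that $r_a(\lambda)=(2ik_a)^{-1}\int v_a(x)e^{-2ik_ax}dx$ satisfies
\[
\big\|\,|r_a|-1_{J_a\setminus\Sigma_a}\big\|_{L^2(J_a)}\le\theta .
\]
Put $Z=W+\eps g(\diag v_a(x))$. For small $\eps$ the operator $-\Delta+Z-\lambda$ is invertible in $L^2_{\pm\beta}$. So Lemma~\ref{splice} applies with $z=-(-\Delta+Z-\lambda)^{-1}(Z-W)u_\infty$. The Born series gives, uniformly on $J$,
\[
M_{++}=1+\eps\,(\text{a diagonal matrix})+O(\eps^2),\qquad M_{+-}=\eps\diag r_a+O(\eps^2).
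\]
Since $M$ preserves $|\alpha^+|^2-|\alpha^-|^2$, the matrices $t=M_{++}^{-1}$ and $\rho=tM_{+-}$ satisfy $tt^*+\rho\rho^*=1$. Hence
\begin{equation}\label{loss}
0\le1-|t_{aa}|^2\le2\eps^2|r_a|^2+O(\eps^4).
\end{equation}
Let $c=\cF f$. By \eqref{pair} and Lemma~\ref{splice}, almost everywhere as $X\to\infty$,
\[
\cF_Xf=c(D)+o(1),\qquad c(D):=D^{-1}t^*D(1+\Gamma)^{-1}c,\qquad\Gamma:=S^*D\rho^*D .
\]

The thresholds are distinct, so every non-trivial integer combination of the $k_a(\lambda)$ is a non-constant analytic function. By the Riemann--Lebesgue lemma, inside integrals over $\lambda$ the matrix $D$ becomes uniformly distributed over the diagonal unitary matrices. The Neumann series shows that the mean of $c(D)_a$ is $\overline{t_{aa}}\,c_a$. This holds for every test function. With suitable phases, therefore, the $H_X$ carry configurations such that
\begin{equation}\label{weak}
T_X\to T\mathbf t\quad\text{weakly}.
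\end{equation}
Here $\mathbf t$ is the identity on the singular summands and multiplication by $|t_{a(i)a(i)}|$ on the others.

Next, $tt^*=1-\rho\rho^*$ and $Sc=\bar c$ give
\[
|c(D)|^2=\operatorname{Re}\langle c,(1-\Gamma)(1+\Gamma)^{-1}c\rangle=|c|^2-2\eps\operatorname{Re}\sum_a\bar r_ac_a^2D_{aa}^2+O(\eps^2)|c|^2 .
\]
The mean of this quantity is exactly $|c|^2$. Expanding the square root, we get
\begin{equation}\label{gain}
\lim_{X\to\infty}\int_J|\cF_Xf|=\int_J|c|-\frac{\eps^2}4\mathcal D(c)+O(\eps^3),\qquad\mathcal D(c):=\int_J\sum_a\frac{|r_a|^2|c_a|^4}{|c|^3},
\end{equation}
with the integrand read as zero where $c=0$. The error term is uniform over configurations, because $\int_J|c|\le|J|^{1/2}\|f\|$.

Given $\tau\ge1$, insert $\lceil\tau/\eps^2\rceil$ such barriers in succession, each sufficiently far away. For small $\eps$, \eqref{gain} shows that after some number $j<\lceil\tau/\eps^2\rceil$ of them we have $\mathcal D\le C/\tau$, where $C$ depends only on $J$ and $f$. By \eqref{weak}, the corresponding isometry is as close to $T\mathbf t^j$ in the weak topology as we wish. By \eqref{loss},
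\[
\int_{K_i}\big(1-|t_{a(i)a(i)}|^j\big)\,d\lambda\le2\tau\theta^2+O(\tau\eps^2).
\]
Now take $\tau$ large, then $\theta$ small, then $\eps$ small. The isometries converge to $T$ weakly, hence strongly. Since $\mathcal D(\cF_nf)\to0$ and $\cF_nf$ is bounded in $L^2$, we obtain \eqref{conc}.

\subsubsection*{Step 2: from small sets to eigenvalues}
By \eqref{conc} and Lemma~\ref{pars}, there are sets of measure tending to zero outside which the spectral measure of $f$ in $J^\circ$ has mass at most $\sum_a\int_{\Sigma_a}|(\cF_nf)_a|^2+o(1)$. By inner regularity we may take these sets to be compact subsets $G_n$ of $J^\circ$. Put
\[
f_n=1_{G_n}(H_n)(1-T_{n,\rm s}T_{n,\rm s}^*)f .
\]
Then
\begin{equation}\label{mass}
\|T_n^*f\|^2+\|f_n\|^2\ge\|1_{J^\circ}(H)f\|^2-o(1).
\end{equation}
We claim that there are $\fc_n'\to\fc$ and finite sets $\mathcal P_n\subset J^\circ\setminus K$ with
\begin{equation}\label{atoms}
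\|1_{\mathcal P_n}(H_n')f\|\ge\|f_n\|-o(1).
\end{equation}

Let $\nu_n$ be the spectral measure of the real vector $f_n$. The map $\Upsilon_n\phi=\phi(H_n)f_n$ is a real intertwining isometry on $L^2(\nu_n)$. Its range is orthogonal to that of $T_{n,\rm s}$, and $\|\Upsilon_n^*f\|=\|f_n\|$. Since $|G_n|\to0$, Lemma~\ref{dos} provides $X_n\to\infty$ such that $[T_{n,\rm s}\oplus\Upsilon_n]_{X_n}\to0$ and $[T_n]_{X_n}$ is bounded. We also require $\alpha^+(e_{a,n},X_n)-\mathbf 1_a\to0$ in measure.

For fixed $n$, approximate the section of $\Upsilon_n$ in $L^2(\nu_n;L^2_\beta)$ by a continuous real section. Then approximate $\nu_n$ weakly by a measure on a finite set $\mathcal P_n\subset J^\circ\setminus K$. This is possible because $K$ is nowhere dense. The resulting family $\tilde\Upsilon_n$ has $\tilde\Upsilon_n\tilde\Upsilon_n^*$ as close as we wish to $\Upsilon_n\Upsilon_n^*$ in the trace norm of $L^2_\beta$. We may therefore assume that $\|\tilde\Upsilon_n^*f\|=\|f_n\|+o(1)$, and that $T_{n,\rm s}\oplus\tilde\Upsilon_n$ satisfies the hypotheses of Proposition~\ref{feed} at $X_n$ with $\delta_n\to0$. The constants are uniform because $\|V_n-V\|_\infty\to0$.

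Part (i) gives \eqref{atoms} and Lemma~\ref{crit}\,(a). For $e=e_{a(i),n}$, part (iii) gives
\[
\int_{K_i}|\alpha(\iota e)-\alpha(e,X_n)|^2\,d\lambda\le C\delta_n[T_n]_{X_n}^2+2\|\Theta1_{x<X_n}T_n\|_{\rm HS}^2\le C\delta_n .
\]
Together with \eqref{local}, this is Lemma~\ref{crit}\,(b). The claim follows.

\subsubsection*{Step 3: from eigenvalues to summands of $A$}
We show that there is $c_0\in(0,1]$, depending only on $W$, $J$ and $\beta$, with the following property. For every configuration $\fc$ and every finite set $\mathcal P\subset J^\circ\setminus K$ there are $\fc_n\to\fc$ with
\begin{equation}\label{capt}
\liminf\|T_n^*f\|^2\ge\|T^*f\|^2+c_0\|1_{\mathcal P}(H)f\|^2 .
\end{equation}

Let $\lambda_l$ be the points of $\mathcal P$ with $1_{\{\lambda_l\}}(H)f\ne0$. Normalise these vectors to obtain real eigenfunctions $\psi_l$, and extend each to a continuous real section $\psi_l(\lambda)$. By Lemma~\ref{model}, choose sets $K_{i_l}$ within distance $1/n$ of $\lambda_l$. For large $n$ they are disjoint from $K$ and from each other. Let $\Psi_l$ be the family on $L^2(K_{i_l},\mu_{i_l})$ with section $\mu_{i_l}(K_{i_l})^{-1/2}\psi_l(\lambda)$, and let $h_l$ be the normalised constant function. Then $\Psi_l-\psi_l\langle h_l,\cdot\rangle\to0$ in the Hilbert--Schmidt norm into $L^2_\beta$.

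Hence, if $X_n\to\infty$ slowly, Proposition~\ref{feed} applies to $T_{\rm s}\oplus\bigoplus_l\Psi_l$ at $X_n$ with $\delta_n\to0$. It yields a contractive family $\Psi$ with $\Psi h_l\to\psi_l$ locally. The new guide need not be tame. We therefore apply Proposition~\ref{feed} a second time, to the singular part of $\Psi$ only, at a point $X_n'$ as distant as we wish. By Lemma~\ref{dos} the parameter $\delta$ is then as small as we wish. The resulting guide is tame. Using (i) and (ii) twice, we verify the hypotheses of Lemma~\ref{crit} and obtain $\fc_n\to\fc$.

A singular index $i_l$ contributes at least $|\langle\psi_l,f\rangle|^2-o(1)$ to $\|T_n^*f\|^2$. Let $i_l$ be absolutely continuous. Let $u(\lambda)$, $\lambda\in K_{i_l}$, be the section of $\Psi$, carried to the final guide by the second map $\iota$. By Lemma~\ref{dos} and (ii), for large $X_n'$,
\[
\int_{K_{i_l}}|\alpha^+(u(\lambda))|^2\,d\lambda\le C_1|K_{i_l}|,
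\]
where $C_1\ge1$ depends only on $W,J,\beta$. By \eqref{pair} and the Cauchy--Schwarz inequality,
\[
|\langle\psi_l,f\rangle|-o(1)\le|K_{i_l}|^{-1/2}\int_{K_{i_l}}|\langle u(\lambda),f\rangle|\,d\lambda\le C_1^{1/2}\|\cF_nf\|_{L^2(K_{i_l})} .
\]
Add $i_l$ to the configuration, with the mode that carries the largest part of the last norm. This proves \eqref{capt} with $c_0=1/(mC_1)$.

\subsubsection*{Step 4: iteration}
Put $p=\|T^*f\|^2$ and $p_*=\|1_{J^\circ}(H)f\|^2$. By \eqref{mass}, along a subsequence either $\|T_n^*f\|^2\ge(p+p_*)/2$ or $\|f_n\|^2\ge(p_*-p)/2-o(1)$. In the second case apply Steps 2 and 3. In both cases $\fc$ is a limit of configurations whose values of $\|T^*f\|^2$ have lower limit at least $p+c_0(p_*-p)/2$. The constant $c_0$ is fixed and $p_*$ is lower semicontinuous. Iteration and a diagonal choice prove Proposition~\ref{back}. \qed

\section{Construction of the domain}\label{s:proof}

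\subsubsection*{Replacing the potential by holes}
We use the following homogenisation theorem \cite{CM,DM}. Let $H$ be a guide and $O\subset\R^d\setminus F$ a bounded open set. There are finite unions $F_n\subset O$ of disjoint closed balls, with $|F_n|\to0$, such that the Dirichlet operators $H_n=-\Delta+V1_{\R^d\setminus O}$ on $\R^d\setminus(F\cup F_n)$ converge to $H$ in the strong resolvent sense. For a potential that is constant on each of finitely many cubes one uses periodic arrays of balls of critical size, and the general case follows by approximation.

\begin{lem}\label{holes}
If $H$ belongs to a configuration, then Lemma~\ref{pert} applies to these $H_n$ for some $X_n\to\infty$.
\end{lem}

\begin{proof}
Let $G_n=(H_n+1)^{-1}$ and $G=(H+1)^{-1}$, extended by zero. They are uniformly bounded in $L^2_\beta(\R^d)$. Let $f_n$ be bounded in this space and put $u_n=(G_n-G)f_n$. Then $u_n$ is locally bounded in $H^1$ and tends to zero weakly, hence locally in $L^2$. Outside a large ball $(H+1)u_n=0$. So $(1-\chi)u_n=-G[H,\chi]u_n\to0$ in $L^2_\beta$, where $\chi$ is a fixed cut-off equal to $1$ on that ball. Thus $G_n\to G$ in the operator norm of $L^2_\beta$.

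Regularity means that $1-(\lambda+1)G$ is surjective on $L^2_\beta$, and the kernel of this operator is $\cN(\lambda)$. Right inverses and kernels of surjective operators are stable under perturbations of small norm. This gives \eqref{reg} uniformly, and maps $j_n\to1$.
\end{proof}

\subsubsection*{The induction}
The conditions in Theorem~\ref{main} are necessary by \eqref{nec}. To prove sufficiency, fix $\eps_0>0$. Let $f_1,f_2,\dots$ be real test functions, dense in the real $L^2(\R^d)$, each repeated infinitely often. Start with an admissible lead $W$, the potential $\Lambda1_{x<0}+W1_{x>0}$, and $F=J=I=\varnothing$.

We construct configurations $\fc_j$, increasing concentric balls $B_j$ exhausting $\R^d$, and vectors $h_j\in\cH_{I_j}$ with the following properties.
\begin{enumerate}
\item[(1)] $V_j=0$ on $B_j$, and $F_{j-1}\subset F_j\subset B_j$. The set $F_j\setminus F_{j-1}$ lies outside $\overline{B_{j-1}}$ and has volume less than $2^{-j}\eps_0$.
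\item[(2)] $B_j\setminus F_j$ contains a ball of radius $j$.
\item[(3)] $I_j\supset I_{j-1}\cup\{j\}$ and $\|T_jh_j-f_j\|_{L^2(\R^d\setminus F_j)}<1/j$.
\item[(4)] $\|(T_j-T_{j-1})h\|<2^{-j}$ for all $h$ in a finite set $\mathcal E_{j-1}\subset\cH_{I_{j-1}}$.
\end{enumerate}
The sets $\mathcal E_j$ increase, $\mathcal E_j$ contains $h_j$, and their union contains a dense subset of every $\cH_{I_l}$.

Given $\fc_{j-1}$, freeze $B_{j-1}$. Apply Proposition~\ref{forth} with $i=\rho_0=j$, $f=f_j$ and small $\eps$. Enlarge the frozen ball to contain the new ball $B'$ on which the potential vanishes, and apply Proposition~\ref{back}. This gives (3) with $h_j=T^*f_j$. Choose a large ball $B_j$ containing the closures of $B_{j-1}$ and $B'$, and apply Lemma~\ref{holes} with $O=B_j\setminus\overline{B_{j-1}\cup B'}$. Each operation changes the isometry as little as we wish on finitely many vectors, so (1)--(4) hold.

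\subsubsection*{The limit}
Put $\Omega=\R^d\setminus\bigcup_jF_j$. The removed balls are disjoint, locally finite and of total volume less than $\eps_0$. As $d\ge2$, the open set $\Omega$ is connected. It is quasi-conical by (1) and (2).

By (4), the $T_j$ converge strongly on every $\cH_{I_l}$, and the limit extends to an isometry $T:\cH\to L^2(\Omega)$. By (3) and (4),
\[
\|Th_j-f_j\|_{L^2(\Omega)}<1/j+2^{-j}.
\]
So $T$ has dense range and is unitary.

Let $h\in\cH_{I_l}$. For $j\ge l$ the functions $T_jh\in H_0^1(\R^d\setminus F_j)$ satisfy $\|\nabla T_jh\|^2\le\langle h,Ah\rangle$, and $-\Delta T_jh=T_jAh$ in $\Omega\cap B_j$. Multiplying by cut-off functions and passing to the limit, we get $Th\in H_0^1(\Omega)$ and $-\Delta Th=TAh$ in $\Omega$. Such vectors $h$ form a core of $A$. Hence $TAT^*\subset-\Delta_{\rm D}^\Omega$, and equality holds because both operators are self-adjoint. Theorem~\ref{main} is proved. \qed

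\section{Discussion}\label{s:disc}

The construction is qualitative and gives no information on the positions and radii of the holes. It also uses infinitely many boundary components. We do not know whether Theorem~\ref{main}\,(i) remains true for simply connected planar domains. In particular, although the theorem provides the quasi-conical domains with dense pure point spectrum envisaged in \cite{KL}, it says nothing about the specific tower of cubes considered there.

For open sets with $\inf\sigma(-\Delta_{\rm D}^\Omega)>0$ there are further restrictions, such as the universal inequalities between low eigenvalues. It is natural to ask whether the measure class and the multiplicity can still be prescribed freely inside an interval of essential spectrum.

\end{document}
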